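\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Th}{Theorem}[section]
\newtheorem*{Thm}{Theorem}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Rem}[Th]{Remark}

\def\cE{\mathcal E}\def\cF{\mathcal F}\def\cG{\mathcal G}\def\cK{\mathcal K}
\def\cL{\mathcal L}\def\cO{\mathcal O}\def\cP{\mathcal P}\def\cQ{\mathcal Q}
\def\cR{\mathcal R}\def\cS{\mathcal S}\def\cH{\mathcal H}\def\cN{\mathcal N}
\def\C{\mathbb C}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\eps{\varepsilon}\def\db{\bar\partial}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\rank}{rank}\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tors}{Tors}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}

\title[Compact moduli spaces of stable sheaves are K\"ahler]{Compact moduli spaces of stable sheaves on K\"ahler manifolds are K\"ahler}
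\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{AMS Classification (2020): 32G13; secondary: 32J27, 14D20.}

\begin{document}

\begin{abstract}
We show that every compact moduli space of Gieseker stable torsion free sheaves on a compact K\"ahler manifold is a K\"ahler space. There is no restriction on the rank, on the dimension or on the singularities of the moduli space. This is the K\"ahler counterpart of the projectivity theorem of Gieseker and Maruyama. It is deduced from a positivity theorem for families of semistable sheaves, in which positive $dd^c$-closed currents on the parameter space play the part of curves.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a projective manifold with an ample line bundle. In \cite{Gie77}, \cite{Mar78} Gieseker and Maruyama constructed the moduli spaces of semistable torsion free sheaves on $X$ and proved that they are projective. The ample classes come from invariant theory, applied to the spaces of sections of high twists of the sheaves, cf.\ \cite{HL}.

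On a compact K\"ahler manifold $(X,\omega)$ there are no such sections, but the Riemann-Roch formula still defines a Hilbert polynomial and hence Gieseker stability. Toma's boundedness theorems \cite{Tom16}, \cite{Tom21} supply the basic finiteness properties, and the stable sheaves form a Hausdorff open subspace $M^s(X,\omega)$ of the moduli space of simple sheaves of \cite{KO89}. Compactness for fixed Chern classes was proved in rank one in \cite{Tom16} and for suitable Mukai vectors on K3 surfaces in \cite{PT17}, and general sufficient conditions are given in \cite{Tom20}.

In this paper we prove the statement which corresponds to projectivity. The terminology and the determinant classes $\lambda_k\in H^2(S,\R)$ are explained in section \ref{classes}.

\begin{Thm}
Let $(X,\omega)$ be a connected compact K\"ahler manifold of dimension $n\ge2$ and let $S$ be a compact complex space, not necessarily reduced. Suppose that:
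\begin{enumerate}
\item $S$ parametrizes a flat, possibly twisted, family of Gieseker semistable torsion free sheaves on $X$;
\item each Jordan-H\"older equivalence class occurs at only finitely many points of $S$.
\end{enumerate}
Then $S$ is a K\"ahler space. More precisely, $t_0\lambda_0+\dots+t_{n-1}\lambda_{n-1}$ is a K\"ahler class as soon as $t_0>0$ and each $t_k$ is large enough with respect to $t_0,\dots,t_{k-1}$.
\end{Thm}

For the proof we use the duality of Harvey and Lawson \cite{HaL83}: a class is K\"ahler if it is positive on all positive $dd^c$-closed currents of bidimension $(1,1)$. The main idea is that an extremal current of this kind behaves like an irreducible curve. It defines a degree, hence Harder-Narasimhan filtrations in the direction of the parameter space, and a family of degree zero is constant. Hermite-Einstein metrics are needed only for the class $\lambda_{n-1}$. The other classes are handled by d\'evissage, and Gieseker semistability enters through a summation by parts. Over algebraic curves, positivity has been derived from filtrations in a similar spirit, for instance in \cite{BM14}, \cite{CP21}.

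The main application is that all compact subspaces of $M^s(X,\omega)$ are K\"ahler, in particular all compact moduli spaces of stable sheaves. For comparison, the locus of slope stable vector bundles has long been known to carry the Petersson-Weil metric, \cite{Kob87}, \cite{ST92}. Its extension as a current is studied in \cite{BiS16}, and the difficulty of extending it as a metric to a compactification is pointed out in \cite{Tel08}. Its class is a multiple of $\lambda_{n-1}$, which already fails to be K\"ahler on the Hilbert schemes of points of a surface. For non-projective K3 surfaces the K\"ahler property of the moduli spaces of \cite{PT17} is the subject of \cite{Per19}; see also \cite{LS26}. These papers rely on hyperk\"ahler geometry. Note that our theorem takes compactness as a hypothesis, and that we do not construct a moduli space for strictly semistable sheaves.

We start by defining the determinant classes. In section \ref{currents} we introduce the degrees attached to a current, and in section \ref{leading} we treat $\lambda_{n-1}$. The positivity theorem is proved in section \ref{main}. We end with the proof of the Theorem and its corollaries.

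\section{Determinant classes}\label{classes}

Throughout, $(X,\omega)$ is as in the Theorem, $V$ is a connected compact complex manifold of dimension $m$ with a hermitian form $\omega_V$, and $p$ is the projection of $X\times S$ or $X\times V$ to the second factor. \emph{General} means outside a proper closed analytic subset. We use without comment generic flatness and generic base change, \cite[Remark 3.2]{Tom16}, and the fact that the general fibers of a torsion free or reflexive sheaf on $X\times V$ have the same property. Real polynomials in $t$ are ordered by their values for $t\gg0$, and we write $\succeq$ for this order.

The Hilbert polynomial and the slope of a coherent sheaf $F$ on $X$ are
$$P_F(t)=\int_X\ch(F)e^{t\omega}\Td(X),\qquad \mu(F)=\frac1{\rank F}\int_Xc_1(F)\omega^{n-1}.$$
One has $P_F\succ0$ if $F\ne0$. A torsion free sheaf $E$ is \emph{semistable} if $P_F/\rank F\preceq P_E/\rank E$ for all non-zero proper subsheaves $F$, and \emph{stable} if the inequality is always strict. Semistable sheaves are slope semistable. Modulo sheaves of codimension at least two, the slope semistable sheaves of a given slope form an abelian category of finite length. Its simple objects are the slope stable reflexive sheaves. The words \emph{factor} and \emph{socle} will refer to this category.

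Let $PH_S$ be the sheaf of real parts of holomorphic functions on $S$, so that $PH_S\cong\cO_S/\R$, \cite{Var89}. A \emph{form with potentials} is a section $\theta$ of $\mathcal C^\infty_S/PH_S$. It has a class in $H^2(S,\R)$, and the classes so obtained are those which vanish in $H^2(S,\cO_S)$. The Levi forms of its potentials define a continuous function $\xi\mapsto\theta(\xi)$ on the Zariski tangent space of $S$. The form is K\"ahler exactly when $\theta(\xi)>0$ for all $\xi\ne0$. Indeed, in a local embedding with equations $f_i$, a potential then becomes strictly plurisubharmonic after adding a large multiple of $\sum|f_i|^2$.

Let $S$ be compact and connected and let $\cF$ be a perfect complex on $X\times S$, for instance a coherent sheaf flat over $S$. We denote by $P_\cF$ the Hilbert polynomial of its derived fibers and by
$$\alpha(\cF)=\sum_{k=0}^n\alpha_k(\cF)t^k\in H^2(S,\R)[t]$$
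the part of cohomological degree two of $p_*(\ch(\cF)e^{t\omega}\Td(X))$. If $\rank\cF\neq0$ we put
$$\lambda(\cF)=\sum_{k=0}^{n-1}\lambda_k(\cF)t^k:=\frac{n!\,\alpha_n(\cF)}{\rank\cF\int_X\omega^n}\,P_\cF-\alpha(\cF).$$
If $\mu$ is the slope of the fibers and $\kappa=\mu/\int_X\omega^n$, then
\begin{equation}\label{top}
(n-1)!\,\lambda_{n-1}(\cF)=p_*\big(-\ch_2(\cF)\omega^{n-1}+\kappa\, c_1(\cF)\omega^n\big).
\end{equation}

\begin{Prop}\label{potentials}
The classes $\alpha_k(\cF)$ and $\lambda_k(\cF)$ are represented by forms with potentials.
\end{Prop}

\begin{proof}
We first recall why, for a perfect complex on a compact complex space $Y$, the class $\ch_j$ vanishes in $H^{2j}(Y,\Omega_Y^{<j})$. We use Gillet's construction \cite{Gil81}. The presheaf of $K$-theory spaces of perfect complexes has stalks $K(\cO_{Y,y})$, so it is locally weakly equivalent to $\Z\times BGL(\cO_Y)^+$. A perfect complex gives a global section of it. Along this section one can pull back any cohomology class of $BGL(\cO_Y)$ with coefficients in a bounded complex of abelian sheaves, functorially in the coefficients. The universal class $\ch_j$ with coefficients in $\C$ gives the topological Chern character, as one sees by passing to the sheaf of continuous functions. It lies in the $j$-th step of the Hodge filtration of $BGL$, \cite[9.1]{Del74}, so its image with coefficients in $\Omega^{<j}$ is zero.

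In particular $\ch_j(\cF)$ vanishes in
$$H^{2j}(X\times S,\Omega^{<j}_{X\times S/S})=\bigoplus_{a+b=2j}\big(H^a(X,\C)/F^j\big)\otimes H^b(S,\cO_S).$$
Thus its K\"unneth component of type $(2j-2,2)$ is sent into $F^jH^{2j-2}(X,\C)\otimes H^2(S,\cO_S)$. In $\alpha_k(\cF)$ this component is multiplied by a class of type $(n+1-j,n+1-j)$ on $X$. Since $F^{n+1}H^{2n}(X,\C)=0$, the image of $\alpha_k(\cF)$ in $H^2(S,\cO_S)$ is zero.
\end{proof}

A \emph{twisted family} $\cE$ over $S$ consists of flat families over the members of an open cover of $S$, with isomorphisms on the overlaps which satisfy the cocycle condition up to invertible functions on $S$. Every subspace of $M^s(X,\omega)$ carries one. We put
$$\lambda(\cE):=\lambda(\cE\otimes p^*W^\vee)/\rank W,$$
where $W$ is a perfect complex of non-zero rank on $S$ with the same twist, for instance the derived restriction of $\cE$ to $\{x\}\times S$. This does not depend on $W$, because $\lambda(\cF\otimes p^*U)=\rank U\cdot\lambda(\cF)$ for untwisted $\cF$ and $U$. The coefficients of $\lambda(\cE)$ are the classes $\lambda_k$ of the Theorem.

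On compact manifolds we shall use the Chern character of coherent sheaves in Bott-Chern cohomology, due to Bismut, Shen and Wei \cite{BSW23}. It refines the topological one, is given by Chern-Weil forms on vector bundles, is additive and multiplicative, commutes with derived pull-back, and satisfies the Grothendieck-Riemann-Roch formula for all holomorphic maps of compact complex manifolds. For a coherent sheaf $\cF$ on $X\times V$ we thus regard $\alpha_k(\cF)$ and $\lambda_k(\cF)$ as elements of $H^{1,1}_{BC}(V,\R)$. Formula \eqref{top} still holds.

\begin{Rem}\label{devissage}
In the Grothendieck group, a sheaf supported on an analytic set $Z$ is a combination of classes $f_!\cF'$, where the maps $f$ are desingularizations of irreducible subvarieties of $Z$. For sheaves on $X\times V$ supported on $Z\times V$ or on $X\times Z$, the same holds with maps $f\times\id$ or $\id\times f$.
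\end{Rem}

Indeed, one filters by the powers of the ideal of $Z$, compares each graded piece with the direct images of its pull-backs to desingularizations of the components of $Z$, and uses induction on $\dim Z$. By Riemann-Roch it follows that for a sheaf of codimension $c$ the classes $\ch_j$ with $j<c$ vanish, and that $\ch_c$ is the class of the associated cycle.

\section{Currents and degrees}\label{currents}

Let $\cP(V)$ be the cone of positive $dd^c$-closed currents of bidimension $(1,1)$ on $V$. They pair with $H^{1,1}_{BC}(V,\R)$, and those of mass $\langle T,\omega_V\rangle=1$ form a compact convex set. We may write $\langle T,\theta\rangle=\int\theta(\xi)\,d\sigma(\xi)$ for a positive measure $\sigma$ on the unit tangent bundle. The words \emph{almost all tangent vectors} refer to such a measure.

The first lemma is an easy case of the extension theorems of \cite{DEE03}.

\begin{Lem}\label{extension}
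Let $B\subsetneq V$ be analytic and let $T$ be a positive $dd^c$-closed current of bidimension $(1,1)$ and of finite mass on $V\setminus B$. Then its extension by zero belongs to $\cP(V)$.
\end{Lem}

\begin{proof}
Take $\psi\le0$ smooth on $V\setminus B$, tending to $-\infty$ along $B$, with $dd^c\psi\ge-C\omega_V$, \cite[Lemma 2.1]{DP04}. Put $u_k=\chi(\psi/k)$, where $\chi$ is smooth and convex, vanishes on $(-\infty,-1]$ and has $\chi(0)=1$. Then $dd^cu_k\ge-C'\omega_V/k$ and $\langle T,dd^cu_k\rangle=0$, so the measure $dd^cu_k\wedge T$ has total variation $O(1/k)$. From $\langle T,dd^c(u_k^2)\rangle=0$ we get $\langle T,du_k\wedge d^cu_k\rangle=O(1/k)$. For $f$ smooth on $V$ expand $\langle T,dd^c(u_kf)\rangle=0$ and use the Cauchy-Schwarz inequality. In the limit this gives $\langle T,dd^cf\rangle=0$.
\end{proof}

Let $A$ be a reduced irreducible compact space with a hermitian form $\omega_A$. We call $\pi:V\to A$ \emph{adapted} if there is an effective divisor $D$ such that $\cO(-D)$ is $\pi$-ample, $V\setminus D$ is the preimage of a smooth Zariski open set $A^\circ$, and $V\setminus D\to A^\circ$ is an unramified covering. By Hironaka's Chow lemma and desingularization, \cite{Hir75}, any generically finite surjection from an irreducible compact space to $A$ becomes adapted after a modification of its source, with $A^\circ$ as small as we wish.

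\begin{Lem}\label{mass}
If $\pi$ is adapted, there is a constant $C$ such that $\langle T,\omega_V\rangle\le C\langle T,\pi^*\omega_A\rangle$ for all positive $dd^c$-closed currents $T$ of bidimension $(1,1)$ on $V\setminus D$.
\end{Lem}

\begin{proof}
For a suitable metric on $\cO(D)$, a positive multiple $\psi$ of $\log|s_D|$ satisfies $dd^c\psi+C\pi^*\omega_A\ge\omega_V$ on $V\setminus D$. Let $\chi_k$ be smooth and convex, zero near $-\infty$, with $\chi_k'=1$ on $[-k,\infty)$. Then $dd^c\chi_k(\psi)+C\pi^*\omega_A\ge\chi_k'(\psi)\omega_V$, and $\chi_k(\psi)$ has compact support in $V\setminus D$. Apply $T$ and let $k\to\infty$.
\end{proof}

\begin{Def}
A non-zero current $T\in\cP(V)$ is \emph{generic} if it spans an extremal ray of $\cP(V)$ and gives no mass to proper analytic subsets of $V$.
\end{Def}

\begin{Lem}\label{lift}
\begin{enumerate}
\item An extremal current in $\cP(V)$ is the direct image of a generic current on a desingularization of an irreducible subvariety of $V$.
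\item If $T$ is generic and $\pi:V'\to V$ is adapted, then $T=\pi_*T'$ for some generic $T'$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) Let $A$ be an irreducible subvariety of least dimension to which the current $T$ gives mass. By Lemma \ref{extension} and extremality, $T$ is concentrated on $A$. Apply $T$ to $dd^c(\rho\sum|f_i|^2)$, where the $f_i$ are local generators of the ideal of $A$ and $\rho$ is a cut-off function. This shows that almost all tangent vectors are tangent to $A$. By Lemmas \ref{mass} and \ref{extension}, $T$ lifts to an adapted desingularization of $A$. The lift gives no mass to proper analytic subsets, and it is extremal because $T$ is.

(2) By the same lemmas the pull-back of $T$ over the unramified locus extends by zero to $\pi^*T\in\cP(V')$. The currents $T'\in\cP(V')$ with $T'\le\pi^*T$ and $\pi_*T'=T$ form a non-empty compact convex set. Let $T'$ be an extreme point. If $T'=T_1+T_2$ with non-zero $T_i\in\cP(V')$, then $\pi_*T_i=c_iT$ with $c_i>0$, and $T_i/c_i$ belongs to the same convex set. Hence $T_i=c_iT'$.
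\end{proof}

\emph{From here to the end of section \ref{main}, $T$ is a generic current on $V$.}

\begin{Lem}\label{generic}
\begin{enumerate}
\item If a closed $(1,1)$-current $\Theta$ satisfies $\Theta\ge\theta$ for a continuous real $(1,1)$-form $\theta$, then its Bott-Chern class satisfies $\{\Theta\}\cdot T\ge\langle T,\theta\rangle$.
\item Let $g$ be a holomorphic map from a dense Zariski open set $V^\circ$ to a Hausdorff complex space. If $dg(\xi)=0$ for almost all $\xi$, then $T$ is concentrated on one fiber of $g$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) By Demailly's regularization theorem \cite{Dem92}, for each $\eps>0$ the class contains a current $\theta_0+dd^c\psi\ge\theta-\eps\omega_V$, where $\theta_0$ is smooth and $\psi$ is smooth outside an analytic set along which it tends to $-\infty$. Replace $\psi$ by a regularized maximum of $\psi$ and $-k$. We get smooth forms in the class which are uniformly bounded below and unchanged on $\{\psi>1-k\}$. The mass of $T$ on $\{\psi\le1-k\}$ tends to zero, and the assertion follows.

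(2) Let $0\le\chi\le1$ be a smooth function on the target. The differential and the Levi form of $\chi\circ g$ vanish on almost all $\xi$, so $(\chi\circ g)T$ is $dd^c$-closed on $V^\circ$. By Lemma \ref{extension} and extremality it is a multiple of $T$. Thus every $\chi\circ g$ is constant almost everywhere.
\end{proof}

For a coherent sheaf $W$ on $V$ we put $\deg W=c_1(W)\cdot T$ and $\nu(W)=\deg W/\rank W$. Effective divisors have non-negative degree by Lemma \ref{generic}. We call a proper analytic subset of $V$ \emph{null} if its components of codimension one have degree zero. For a coherent sheaf $\cF$ on $X\times V$ we define the real polynomial $a(\cF)=\sum a_k(\cF)t^k:=\alpha(\cF)\cdot T$. If $\rank\cF>0$ we also put
$$\nu(\cF):=\frac{p_*(c_1(\cF)\omega^n)\cdot T}{\rank\cF\int_X\omega^n},\qquad h(\cF)=\sum h_k(\cF)t^k:=\lambda(\cF)\cdot T=\nu(\cF)P_\cF-a(\cF).$$
Let $0=\cF_0\subset\dots\subset\cF_l=\cF$ be a filtration with quotients $\cG_j$ of positive rank. Summation by parts gives
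\begin{equation}\label{abel}
h(\cF)=\sum_{j=1}^lh(\cG_j)+\sum_{j=1}^{l-1}\big(\nu(\cG_j)-\nu(\cG_{j+1})\big)\Big(\frac{\rank\cF_j}{\rank\cF}P_\cF-P_{\cF_j}\Big).
\end{equation}
In particular $h_{n-1}$ is additive when the general fibers of all the $\cG_j$ have the same slope.

\begin{Lem}\label{rules}
Let $\cF$ be a coherent sheaf on $X\times V$.
\begin{enumerate}
\item If $\cF=F\boxtimes W$, then $a(\cF)=P_F\deg W$. In positive rank, $\nu(\cF)=\nu(W)$ and $h(\cF)=0$.
\item If $p(\Supp\cF)\ne V$, then $a(\cF)\succeq0$. Equality implies that $p(\Supp\cF)$ is null.
\item If $\dim\Supp\cF\le m+d$, then $a_k(\cF)=0$ for $k>d+1$ and $a_{d+1}(\cF)\ge0$. If $a_{d+1}(\cF)=0$, each $(m+d)$-dimensional component of $\Supp\cF$ which dominates $V$ is a product $Z\times V$.
\item Suppose that $\Supp\cF\subset Z\times V$ with $Z$ of pure dimension $d$. On each component $Z_i$ choose a smooth point of $Z$ and a local holomorphic retraction $\rho_i$ of $X$ onto a neighbourhood $U_i$ of this point in $Z_i$. For $x\in U_i$ let $\cF^x$ be the restriction of $(\rho_i\times\id)_*\cF$ to $\{x\}\times V$. Then for general $x_i\in U_i$ and any $\nu\in\R$, the coefficient of $t^d$ in $a(\cF)-\nu P_\cF$ is
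$$\frac1{d!}\sum_i\big(\deg\cF^{x_i}-\nu\rank\cF^{x_i}\big)\int_{Z_i}\omega^d.$$
\end{enumerate}
\end{Lem}

\begin{proof}
(1) is the multiplicativity of $\ch$.

(2) By Remark \ref{devissage} and Riemann-Roch, $\alpha(\cF)=\sum P_D[D]$. Here $D$ runs over the prime divisors in $p(\Supp\cF)$, and $P_D\succ0$ is the sum of the Hilbert polynomials of the sheaves $\mathcal I_D^j\cF/\mathcal I_D^{j+1}\cF$ at a general point of $D$.

(3) The vanishing follows from Remark \ref{devissage}, and $\alpha_{d+1}(\cF)$ is a positive combination of the closed positive currents $p_*([Y]\wedge\omega^{d+1})$, where $Y$ runs over the $(m+d)$-dimensional components of the support. So $a_{d+1}(\cF)\ge0$.

Suppose that $Y$ dominates $V$ and that its current has degree zero. Over a dense Zariski open set $V^\circ$, $Y$ is flat with reduced fibers and defines a map $g$ to the Douady space of $X$. Let $0\le\rho\le1$ be smooth with compact support in the locus where $Y\to V^\circ$ is smooth. Our current dominates the smooth form $p_*(\rho\,\omega^{d+1}|_Y)$. The value of this form on $\xi\in T_qV$ is a positive multiple of $\int_{Y_q}\rho\,|dg(\xi)|^2\omega^d$, where $dg(\xi)$ is viewed as a normal vector field. By Lemma \ref{generic}(1) and since $Y_q$ is reduced, $dg(\xi)=0$ for almost all $\xi$. By Lemma \ref{generic}(2), $T$ is concentrated on the set where $Y_q$ equals a fixed $Z$. The analytic set $\{q\mid Z\times\{q\}\subset Y\}$ is then all of $V$, and $Y=Z\times V$.

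(4) Both sides are additive. By Remark \ref{devissage} and Riemann-Roch it suffices to consider $(f\times\id)_!\cF'$, where $f:Z'\to Z_i$ is a desingularization; subvarieties of smaller dimension contribute zero to both sides. In this case
$$d!\,a_d=\int_{x\in Z'}\deg\big(\det\cF'|_{\{x\}\times V}\big)\,f^*\omega^d.$$
The function under the integral is the direct image of $c_1(\det\cF')\wedge T$. It is pluriharmonic because $dd^cT=0$, hence constant. The formula for the coefficient of $P_\cF$ is clear.
\end{proof}

\begin{Lem}\label{maximum}
Let $\cF$ be torsion free on $X\times V$ or on $V$. Consider a set of saturated subsheaves which contains $\cF$ and is closed under intersections and saturated sums. Then $\nu$ attains a maximum on its non-zero members.
\end{Lem}

\begin{proof}
The second case follows from the first by pull-back. Let $\tau:Y\to X\times V$ be a projective modification with $Y$ smooth and $\tau^*\cF/\Tors$ locally free, and fix a hermitian metric on this bundle. Choose a hermitian form $\omega_Y=\eta+C_0\tau^*(\omega+\omega_V)$ with $\eta$ closed. If $\hat\cS$ is the saturated transform of a saturated subsheaf $\cS$, the induced singular metric gives a current $\ge-C\omega_Y$ in $-c_1(\hat\cS)$, with $C$ independent of $\cS$. Thus $C\tau_*\eta-c_1(\cS)$ contains a current $\ge-CC_0(\omega+\omega_V)$. Multiply by $\omega^n$, push forward to $V$ and apply Lemma \ref{generic}(1). We see that the supremum $\nu^*$ of $\nu$ is finite.

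We conclude as in \cite{GKP16}. Take members $\cS_i$ of a fixed rank, as large as possible, with $\nu(\cS_i)\to\nu^*$. If the supremum is not attained we may suppose $\cS_i\ne\cS_{i+1}$. Since $\cS_i\cap\cS_{i+1}$ is zero or has $\nu\le\nu^*$, the value of $\nu$ on the saturation of $\cS_i+\cS_{i+1}$ also tends to $\nu^*$. These sheaves have larger rank, a contradiction.
\end{proof}

A torsion free sheaf $W$ on $V$ is \emph{$T$-stable} if $\nu(W')<\nu(W)$ for all subsheaves $W'$ of intermediate rank.

\begin{Lem}\label{schur}
Let $W$ and $W'$ be $T$-stable with $\nu(W)=\nu(W')=\nu$.
\begin{enumerate}
\item A non-zero meromorphic homomorphism $W\dashrightarrow W'$ with poles in a null set is an isomorphism outside a null set. If $W'=W$, it is a constant scalar.
\item A quotient $Q$ of $\C^l\otimes W$ satisfies $\deg Q\ge\nu\rank Q$. In case of equality its kernel is generically $K\otimes W$ for a linear subspace $K\subset\C^l$.
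\end{enumerate}
\end{Lem}

\begin{proof}
A meromorphic function $f$ whose polar divisor is null is constant. Indeed, the pull-back of the Fubini-Study form by $f$ is a positive current in the class of this divisor, so by Lemma \ref{generic} $T$ is concentrated on a level set of $f$.

A homomorphism $u$ as in (1) maps $W$ to $W'^{\vee\vee}(D)$ with $D$ null. The usual comparison of slopes shows that it is generically bijective and that $\det u$ vanishes only along a null set. If $W'=W$, the characteristic polynomial of $u$ is constant. For a root $c$ the map $u-c$ is not generically bijective, so it is zero.

Modulo sheaves with null support, the torsion free sheaves of slope $\nu$ without subsheaves of greater slope form an abelian category, which is closed under extensions. In it $W$ is simple and has endomorphism ring $\C$. This gives (2).
\end{proof}

\begin{Prop}\label{quotients}
Let $F$ be a coherent sheaf on $X$, let $W$ be $T$-stable and let $\cQ=(F\boxtimes W)/\cK$ be a coherent quotient. Then $a(\cQ)\succeq\nu(W)P_\cQ$. If equality holds, there is a coherent subsheaf $K\subset F$ such that $\cK=K\boxtimes W$ over the complement of a null set.
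\end{Prop}

\begin{proof}
By Lemma \ref{rules}(2) we may divide $\cQ$ by its largest subsheaf whose support does not dominate $V$. We may then suppose that $\cQ\ne0$ has dimension $m+d$ with $d\ge0$, and we use induction on $d$.

The polynomial $a(\cQ)-\nu(W)P_\cQ$ has degree at most $d+1$. By Lemma \ref{rules}(3) we are done unless $a_{d+1}(\cQ)=0$. In that case the largest pure $(m+d)$-dimensional quotient $\bar\cQ$ of $\cQ$ has support $Z\times V$, with $Z$ of pure dimension $d$. By the same lemma the kernel $\cQ'$ of $\cQ\to\bar\cQ$ makes a non-negative contribution to the coefficient of $t^d$.

The contribution of $\bar\cQ$ is given by Lemma \ref{rules}(4). For $l$ large, $\bar\cQ^x$ is a quotient of $F^x\otimes W$, where $F^x$ is the fiber of $\rho_{i*}(F/\mathcal I_Z^lF)$ at $x$. By Lemma \ref{schur}(2) this contribution is non-negative too. We are done unless it is zero. Then for each $i$ and general $x\in U_i$ the kernel of $F^x\otimes W\to\bar\cQ^x$ is generically of the form $K^x\otimes W$.

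Choose a general $q\in V$ and a non-zero vector $w$ in the fiber of $W$ at $q$. Let $F/K'$ be the largest pure $d$-dimensional quotient of the image of the map $F\to\bar\cQ_q$, $s\mapsto s\otimes w$. The quotients $(F/K')\boxtimes W$ and $\bar\cQ$ of $F\boxtimes W$ are pure, are supported on $Z\times V$, and agree on a non-empty open subset of each $Z_i\times V$. They are therefore equal. Hence $a(\bar\cQ)=\nu(W)P_{\bar\cQ}$, and the induction hypothesis applies to $\cQ'=(K'\boxtimes W)/\cK$.
\end{proof}

\section{The leading coefficient}\label{leading}

The aim of this section is the following statement.

\begin{Prop}\label{PW}
Let $\cR$ be a reflexive sheaf on $X\times V$ whose general fiber is of the form $F_q^{\oplus k}$ with $F_q$ slope stable. Then $h_{n-1}(\cR)\ge0$. If equality holds, the general fibers of $\cR$ are isomorphic to one another.
\end{Prop}

We need a lemma of Hartogs type. Let $\Sigma\subset X$ be a closed set of zero $(2n-2)$-dimensional Hausdorff measure. Holomorphic functions extend across $\Sigma$ by \cite{Shi68}, hence so do sections of reflexive sheaves.

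\begin{Lem}\label{hartogs}
Let $E$ be a hermitian holomorphic vector bundle on $X\setminus\Sigma$.
\begin{enumerate}
\item There is a compact set $K\subset X\setminus\Sigma$ with the following property. Let $\db_i$ be holomorphic structures on $E$ and $u_i$ smooth sections, defined on the members of an exhaustion of $X\setminus\Sigma$. Suppose that $\db_i\to\db$ in $C^\infty_{loc}$, that $u_i$ is bounded in $L^2(K)$ and that $\db_iu_i$ is bounded in $L^2_{loc}$. Then a subsequence of $(u_i)$ converges in $L^2_{loc}$.
\item A smooth $E$-valued $(0,1)$-form which is a limit in $L^2_{loc}$ of smooth $\db$-exact forms is $\db$-exact.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) In a chart, almost every complex line through a given point misses $\Sigma$ outside this point, because radial projection is locally Lipschitz. So each $z\in\Sigma$ is the center of a disc whose boundary has a compact neighbourhood $K_z$ disjoint from $\Sigma$. Each $y\notin\Sigma$ near $z$ is then the center of a closed disc disjoint from $\Sigma$ with boundary in the interior of $K_z$. By compactness we find $K$ such that each point of $X\setminus\Sigma$ lies in the interior of $K$ or is the center of such a disc with boundary in the interior of $K$.

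Trivialize $E$ holomorphically on a thin tube $N$ of parallel discs. The Cauchy-Pompeiu formula, applied to $u$ times a cut-off function, gives
$$\|u\|_{L^2(N)}\le C\big(\|u\|_{L^2(K)}+\|\db u\|_{L^2(N)}\big).$$
For large $i$ the same holds for $\db_i$, with constant $2C$. Thus $(u_i)$ is bounded in $L^2_{loc}$, and we conclude by ellipticity and Rellich's theorem.

(2) By (1) the holomorphic sections form a finite dimensional space. Let $\db u_i\to b$. We may take $u_i$ orthogonal to this space in $L^2(K)$. If $\|u_i\|_{L^2(K)}$ were unbounded, (1) would give after normalization a holomorphic section of norm one orthogonal to itself. So a subsequence converges to a solution of $\db u=b$, which is smooth.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PW}]
\emph{Step 1. Hermite-Einstein metrics.}
The singular set $B$ of $\cR$ has codimension at least three. Let $\tau:Y\to X\times V$ be a projective modification, isomorphic outside $B$, with $Y$ smooth and $\hat\cR=\tau^*\cR/\Tors$ locally free. Put $f=p\circ\tau$ and fix a hermitian metric $H_0$ on $\hat\cR$. The difference between $\hat\cR$ and the derived pull-back of $\cR$ is supported over $B$, so Remark \ref{devissage} gives
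\begin{equation}\label{push}
\tau_*\ch_j(\hat\cR)=\ch_j(\cR)\qquad(j\le2).
\end{equation}
Choose a closed $(1,1)$-form $\eta$ on $Y$ with $\eta+Cf^*\omega_V>0$ and put $\omega_\eps=\tau^*\omega+\eps\eta$.

Let $V^\circ$ be a dense Zariski open set over which $f$ is smooth, $Y_q\to X$ is a modification, $B_q$ has codimension at least three, and $\cR$ is flat with reflexive fibers $F_q^{\oplus k}$ as in the statement. Locally on $V^\circ$ the algebra $p_*\cE nd(\cR)$ is a matrix algebra, so $\cR=\cF^{\oplus k}$ and $\hat\cR=\hat\cF^{\oplus k}$ for a flat family $\cF$ with fibers $F_q$. We get a holomorphic map $g:V^\circ\to M^s(X,\omega)$.

Let $\mu=\mu(F_q)$. The torsion free quotients of slope at most $\mu+1$ of the sheaves $\cR_q$ form a bounded set by \cite[Lemma 4.3]{Tom16}, so their slopes take finitely many values. Hence for some $\delta>0$ all subsheaves of intermediate rank of all the $F_q$ have slope at most $\mu-\delta$. For subsheaves of $\hat\cR_q$ the numbers $\int_{Y_q}c_1\,\tau^*\omega^{n-1-j}\eta^j$ are bounded above, uniformly in $q$, by the Chern-Weil formula for $H_0$. So for small $\eps>0$ all the bundles $\hat\cF_q$, $q\in V^\circ$, are slope stable for $\omega_\eps$. By \cite{UY86} they carry Hermite-Einstein metrics. These can locally be chosen to depend smoothly on $q$, by the implicit function theorem. We denote them, and the induced metrics on $\hat\cR$, by $H_\eps$.

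\emph{Step 2. Almost positive currents.}
For a metric $H$ on $\hat\cR$ with curvature $R_H$ on the total space, put $\Phi_H=\frac i{2\pi}R_H-\kappa_\eps\omega_\eps\id$. The constant $\kappa_\eps$ is chosen so that the Einstein equation reads $\Phi_{H_\eps}\wedge\omega_\eps^{n-1}=0$ on the fibers. Put
$$\theta_\eps=-\tfrac12f_*\big(\tr(\Phi_{H_0}^2)\wedge\omega_\eps^{n-1}\big),\qquad \Theta_\eps=-\tfrac12f_*\big(\tr(\Phi_{H_\eps}^2)\wedge\omega_\eps^{n-1}\big).$$
The first is a closed current on $V$. Its class tends to $(n-1)!\,\lambda_{n-1}(\cR)$ as $\eps\to0$, by \eqref{top}, \eqref{push} and $\omega^{n+1}=0$. By Bott-Chern transgression, $\Theta_\eps=\theta_\eps+dd^c\varphi_\eps$ on $V^\circ$, where $\varphi_\eps(q)$ is a positive constant times the Donaldson functional of $H_\eps$ relative to $H_0$ on $Y_q$. Hermite-Einstein metrics minimize this functional, \cite{Don85}, \cite[Chapter VI]{Kob87}. Therefore $\varphi_\eps$ is a well defined smooth function on $V^\circ$, and $\varphi_\eps\le0$.

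We compute $\Theta_\eps$ as in \cite{ST92}, keeping the term due to the variation of $Y_q$. For $\xi\in T_qV$ let $v$ be its lift along $Y_q$ which is $\omega_\eps$-orthogonal to the fiber. Decompose $\Phi=\Phi_{H_\eps}$ into vertical, mixed and horizontal parts. The product of the vertical and the horizontal part drops out by the Einstein equation. The Hodge-Riemann identities then give
$$\Theta_\eps(\xi)=c\int_{Y_q}|\iota_v\Phi|^2\omega_\eps^n+c'\int_{Y_q}\omega_\eps(v)\,|\Phi|^2\omega_\eps^n,$$
where $\iota_v\Phi$ and $\Phi$ are restricted to $Y_q$ and $c,c'>0$ depend only on $n$. The first term is a smooth semipositive form $w_\eps(\xi)$ on $V^\circ$. In the second, $\omega_\eps(v)\ge-\eps C\omega_V(\xi)$, and $\int_{Y_q}|\Phi|^2\omega_\eps^n$ is a characteristic number which stays bounded as $\eps\to0$. Thus
$$\Theta_\eps\ge w_\eps-\eps C'\omega_V\quad\text{on }V^\circ.$$

We claim that $\Theta_\eps$ extends to a closed current $\ge-\eps C'\omega_V$ on $V$ in the class of $\theta_\eps$. Over a small open set of $V$ there is a K\"ahler form $\omega'$ on $Y$ with $\pm\theta_\eps\le f_*\omega'^{\,n+1}$. Where $f$ is equidimensional, the current $f_*\omega'^{\,n+1}$ has continuous local potentials, by \cite[Theorem 2]{Var89} and the continuity of fiber integrals. So there the potentials of $\theta_\eps$ are locally bounded. Since $\varphi_\eps\le0$, the quasi-plurisubharmonic potentials of $\Theta_\eps$ are locally bounded above and extend. The rest of $V$ has codimension at least two. The current extends across it by \cite{Har74}, and its class is that of $\theta_\eps$ because pluriharmonic functions extend as well. This proves the claim.

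Now apply Lemma \ref{generic}(1) with $\theta=\chi w_\eps-\eps C'\omega_V$, for cut-off functions $\chi$ increasing to $1$ on $V^\circ$. We obtain
\begin{equation}\label{fatou}
(n-1)!\,h_{n-1}(\cR)\ge\limsup_{\eps\to0}\langle T,w_\eps\rangle\ge0.
\end{equation}

\emph{Step 3. The case of equality.}
Suppose $h_{n-1}(\cR)=0$. By \eqref{fatou}, along some sequence $\eps\to0$ we have $w_\eps(\xi)\to0$ for almost all $\xi$. Fix such a vector $\xi\in T_qV^\circ$. We show that $dg(\xi)=0$.

We first control the metrics $H_\eps$ on $F_q$, by an argument of the kind used in \cite{Che25}. On $X\setminus B_q$ the forms $\omega_\eps$ converge to $\omega$ in $C^\infty_{loc}$, and the curvatures of the $H_\eps$ are bounded in $L^2$. By Uhlenbeck's compactness theorem, \cite{Nak88}, \cite{Tia00}, a subsequence of the connections converges modulo gauge in $C^\infty_{loc}$ outside a closed set $\Sigma\supset B_q$ of finite $(2n-4)$-dimensional Hausdorff measure. The limit is Hermite-Einstein with square integrable curvature. By \cite[Theorems 2 and 3]{BS94} it extends to a slope polystable reflexive sheaf $F_\infty$ on $X$. Its slope is determined by the Einstein constant and equals $\mu$.

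The gauge transformations are maps $u_\eps:F_q\to F_\infty$, holomorphic for structures which converge to that of $F_\infty$. Fix a metric on $F_q$ over $X\setminus\Sigma$ and rescale $u_\eps$ to have norm one in $L^2(K)$. By Lemma \ref{hartogs}(1) and elliptic regularity a subsequence converges in $C^\infty_{loc}$ to a non-zero holomorphic map $u$, which extends to $X$. As $F_q$ is slope stable and $F_\infty$ is slope semistable of the same rank and slope, $u$ is injective and $\det u$ has no zeros. Hence suitable constant multiples of the $H_\eps$ converge in $C^\infty_{loc}(X\setminus\Sigma)$ to a metric on $F_q$.

On $X\setminus B_q$ the vector $\xi$ also has its product lift. Contracting the curvature of $(\cF,H_\eps)$ with this lift gives an $\cE nd(F_q)$-valued $(0,1)$-form $b_\eps$. Up to sign it represents the restriction of the Kodaira-Spencer class $dg(\xi)\in\Ext^1(F_q,F_q)$. On compact subsets of $X\setminus\Sigma$, the lift $v$ converges to the product lift and the vertical curvature is bounded. Also $\iota_v\omega_\eps=0$ on the fiber. So $w_\eps(\xi)\to0$ implies that $b_\eps\to0$ in $L^2_{loc}(X\setminus\Sigma)$. The $b_\eps$ are cohomologous, so they are exact by Lemma \ref{hartogs}(2). The extension $0\to F_q\to\tilde F\to F_q\to0$ of class $dg(\xi)$ thus has a retraction $\tilde F\to F_q$ on $X\setminus\Sigma$. This retraction extends to $X$ because $F_q$ is reflexive. Hence $dg(\xi)=0$.

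By Lemma \ref{generic}(2), $T$ is concentrated on the set where $F_q$ is isomorphic to a fixed sheaf $F$. This set meets the dense Zariski open subset of $V$ on which $\dim\Hom(\cR_q,F)$ takes its generic value. So $\Hom(F_q,F)\ne0$, that is $F_q\cong F$, for general $q$.
\end{proof}

\section{A positivity theorem}\label{main}

The Theorem will be deduced from the following result.

\begin{Th}\label{positivity}
Let $\cE$ be a flat family of semistable torsion free sheaves on $X$, parametrized by a connected compact complex manifold $V$, and let $T\in\cP(V)$ be generic. Then $\lambda(\cE)\cdot T\succeq0$. If $\lambda(\cE)\cdot T=0$, the general fibers of $\cE$ are Jordan-H\"older equivalent to one another.
\end{Th}

To apply Proposition \ref{PW} we need a consequence of Toma's boundedness theorems.

\begin{Lem}\label{isotypic}
Let $\cG$ be a torsion free sheaf on $X\times V$ whose general fibers are slope semistable of slope $\mu$. After an adapted base change and division by torsion, $\cG$ has a filtration with torsion free quotients whose reflexive hulls are as in Proposition \ref{PW}, with $\mu(F_q)=\mu$.
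\end{Lem}

\begin{proof}
The non-zero torsion free quotients of slope $\mu$ of the general fibers form a bounded set, \cite[Lemma 4.3]{Tom16}, and so have finitely many Hilbert polynomials. The part $R$ of the relative Douady space of quotients of $\cG$ which corresponds to these polynomials is compact. This is the relative form of \cite[Corollary 5.3]{Tom16}, proved in \cite{Tom21}.

Among the irreducible components of $R$ which dominate $V$ choose one whose quotients have least rank, and let $R'$ be a desingularization of it. Over a general $q$ each quotient $\cQ_s$, $s\in R'_q$, has torsion only in codimension at least two, and $\cQ_s^{\vee\vee}$ is slope stable by minimality of the rank. After the base change given by the Stein factorization, and modifications, we may suppose that $\rho:R'\to V$ has connected fibers. For each of the finitely many factors $F$ of $\cG_q$, the set
$$\{s\in R'_q\mid\cQ_s^{\vee\vee}\cong F\}=\{s\in R'_q\mid\Hom(\cQ_s,F)\ne0\}$$
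is closed. So only one factor $F_q$ occurs.

Let $\cS$ be the kernel of $\cG\to(\id\times\rho)_*(\cQ/\Tors)$. It is saturated and of smaller rank than $\cG$. For general $q$, generic base change shows that $\cS_q$ is the intersection of the kernels of the maps $\cG_q\to\cQ_s^{\vee\vee}$, $s$ general in $R'_q$. These kernels are saturated, so finitely many suffice. Hence $\cG_q/\cS_q$ embeds in a sum of copies of $F_q$. It therefore has slope $\mu$, and its reflexive hull is such a sum. We conclude by induction on the rank, applied to $\cS$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{positivity}]
Let $\mu$ be the slope of the fibers.

\emph{Step 1. Reduction to constant factors.}
Since $\cE$ is flat, $\lambda(\cE)$ commutes with base change. By Lemmas \ref{lift}(2) and \ref{isotypic} we may assume that $\cE$ has a filtration as in Lemma \ref{isotypic}. For each of its quotients $\cL$ we have
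\begin{equation}\label{hull}
h_{n-1}(\cL)=h_{n-1}(\cL^{\vee\vee})+a_{n-1}(\cL^{\vee\vee}/\cL).
\end{equation}
Both terms are non-negative, by Proposition \ref{PW} and Lemma \ref{rules}(3). So $h_{n-1}(\cE)\ge0$, and we are done unless $h_{n-1}(\cE)=0$. We assume this from now on. By Proposition \ref{PW} the factors of the general fiber then belong to a fixed list $F_1,\dots,F_s$ of pairwise non-isomorphic slope stable reflexive sheaves.

\emph{Step 2. A filtration defined by $T$.}
Call a subsheaf of $\cE$ \emph{admissible} if it is saturated and its general fiber is zero or has slope $\mu$. We use the same word for the quotient of one admissible subsheaf by another, and for the corresponding subsheaves of this quotient. Admissible subsheaves are closed under intersections and saturated sums.

By Lemma \ref{maximum} there is an admissible subsheaf $\cE_1$ on which $\nu$ is maximal. We take it of least rank and repeat the construction with $\cE/\cE_1$. This gives an admissible filtration $0=\cE_0\subset\dots\subset\cE_l=\cE$ whose quotients $\cG_j$ have the following properties:
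\begin{enumerate}
\item[(a)] $\nu(\cG_1)\ge\dots\ge\nu(\cG_l)$;
\item[(b)] $\nu(\cS)<\nu(\cG_j)$ for every admissible $\cS$ with $0\ne\cS\subsetneq\cG_j$.
\end{enumerate}
The next two steps show that $\cG_j^{\vee\vee}$ is the exterior product of one of the $F_i$ with a $T$-stable sheaf.

\emph{Step 3. The socle layers.}
Let $\cG$ be an admissible subquotient. Intersect it with the image of the evaluation map
$$\bigoplus_iF_i\boxtimes p_*\cH om(F_i\boxtimes\cO_V,\cG^{\vee\vee})\to\cG^{\vee\vee}$$
and saturate. The result is an admissible subsheaf whose general fiber is the socle of $\cG_q$. By iteration each $\cG_j$ acquires an admissible filtration which induces the socle filtration on the general fiber. We call its quotients \emph{layers}.

A torsion free sheaf on $X\times V$ is flat over the general point of any divisor of $V$, by generic flatness along the divisor and the local criterion. So all our subquotients of $\cE$ are flat over the complement $V_0$ of an analytic set of codimension at least two. For $q\in V_0$ their fibers are quotients of subsheaves of slope $\mu$ of the semistable sheaf $\cE_q$, and have slope $\mu$. They are therefore slope semistable modulo torsion of codimension at least two.

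Let $\cL$ be a layer, with $\cL_q^{\vee\vee}\cong\bigoplus F_i^{\oplus k_i}$ for general $q$. For every $q\in V_0$ we have $\dim\Hom(\cL_q,F_i)\ge k_i$ by semicontinuity. The map
$$\cL_q\to\bigoplus_iF_i\otimes\Hom(\cL_q,F_i)^\vee$$
is surjective in codimension one by semistability. Comparing ranks, we see that $\dim\Hom(\cL_q,F_i)=k_i$ and that the map is an isomorphism in codimension one. So $p_*\cH om(\cL,F_i\boxtimes\cO_V)$ is locally free on $V_0$ and commutes with base change there, \cite{Fle81}. Let $W_i(\cL)$ be its dual. We obtain
$$\cL^{\vee\vee}=\bigoplus_iF_i\boxtimes W_i(\cL).$$
Moreover the fibers of $\Supp(\cL^{\vee\vee}/\cL)$ over $V_0$ have codimension at least two in $X$.

Now $h_{n-1}(\cL^{\vee\vee})=0$ by Lemma \ref{rules}(1), and the sum of $h_{n-1}(\cL)$ over all layers is $h_{n-1}(\cE)=0$. By \eqref{hull} and Lemma \ref{rules}(3), the components of codimension two of $\Supp(\cL^{\vee\vee}/\cL)$ which dominate $V$ are products. The other components of codimension two do not meet $X\times V_0$. So there is an analytic set $Z\subset X$ of codimension at least two such that, with $X^\circ=X\setminus Z$, the $F_i$ are locally free on $X^\circ$ and every layer coincides with its reflexive hull on $X^\circ\times V_0$ outside an analytic set of codimension at least three.

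\emph{Step 4. Each $\cG_j$ has only one layer.}
Let $0\to\cL'\to\cN\to\cL''\to0$ be the extension formed by two consecutive layers of $\cG_j$. The group $H^1$ of a vector bundle is unchanged by removing an analytic set of codimension at least three, \cite{Sch61}. Hence $\cN$ determines an extension of the bundle $\cL''^{\vee\vee}$ by the bundle $\cL'^{\vee\vee}$ on all of $X^\circ\times V_0$. Let $e$ be a Dolbeault representative of its class.

Let $\ell$ be a $\db$-closed current of bidegree $(n,n-1)$ with compact support in $X^\circ$ and with values in $\cH om(F_k,F_i)$. Pairing $e$ with $\ell$ along the fibers gives a holomorphic map
$$e_\ell:W_i(\cL'')\to W_k(\cL')$$
on $V_0$. It extends to $V$ by reflexivity.

Suppose that, at a general point $q$, a non-zero vector $w$ of $W_i(\cL'')$ is killed by all the $e_\ell$. By the Hahn-Banach theorem the form which defines the induced extension of $F_i\otimes w$ by $\cL_q'^{\vee\vee}$ on $X^\circ$ is a limit of exact forms. By Lemma \ref{hartogs}(2) this extension splits. The splitting extends to a map $F_i\to\cN_q^{\vee\vee}$ whose image is not contained in $\cL_q'^{\vee\vee}$. This is impossible, since $\cL'_q$ is the socle of $\cN_q$.

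Therefore finitely many maps $e_\ell$ embed $W_i(\cL'')$ in a sum of copies of the sheaves $W_k(\cL')$. Write $\nu_{\max}(\cL)$ for the maximum of $\nu$ on the non-zero subsheaves of the $W_i(\cL)$, which exists by Lemma \ref{maximum}. We have shown that $\nu_{\max}(\cL'')\le\nu_{\max}(\cL')$. Since $\nu(\cG_j)$ is a weighted average of the numbers $\nu(W_i(\cL))$, the first layer $\cL\subset\cG_j$ has a subsheaf $W\subset W_i(\cL)$, for some $i$, with $\nu(W)\ge\nu(\cG_j)$.

For any such $W$, the saturation of $\cL\cap(F_i\boxtimes W)$ is admissible and has $\nu\ge\nu(\cG_j)$. By (b) it is all of $\cG_j$. We conclude that
$$\cG_j^{\vee\vee}=F_{i(j)}\boxtimes W_j,\qquad W_j\ \text{$T$-stable},\qquad\nu(W_j)=\nu(\cG_j).$$

\emph{Step 5. The inequality.}
Put $\cQ_j=\cG_j^{\vee\vee}/\cG_j$. By Lemma \ref{rules}(1) and Proposition \ref{quotients},
$$h(\cG_j)=a(\cQ_j)-\nu(W_j)P_{\cQ_j}\succeq0.$$
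In formula \eqref{abel} for the filtration $(\cE_j)$, the remaining terms are $\succeq0$ by (a) and by the semistability of the general fiber. Hence $h(\cE)\succeq0$.

\emph{Step 6. The case of equality.}
Suppose $h(\cE)=0$, so that all terms in \eqref{abel} vanish. Keep only those $\cE_j$ at which $\nu$ drops. Their general fibers have the same reduced Hilbert polynomial as $\cE_q$. It is thus enough to show that each quotient $\cF$ of this coarser filtration has isomorphic general fibers.

The sheaf $\cF$ is an iterated extension of some of the $\cG_j$, all with the same value of $\nu$. By Proposition \ref{quotients} there are subsheaves $K_j\subset F_{i(j)}$ and a null set $N$ such that $\cG_j=K_j\boxtimes W_j$ over $V\setminus N$. Let $\mathcal A$ be the abelian category of coherent sheaves on $V$ modulo those supported on $N$. By Lemma \ref{schur}(1) we may enlarge $N$ so that these $W_j$ are locally free off $N$ and every non-zero morphism between two of them in $\mathcal A$ is an isomorphism. Their iterated extensions then form a subcategory $\mathcal W\subset\mathcal A$ which is closed under kernels, cokernels and extensions, \cite[1.2]{Rin76}.

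Let $q\in V\setminus N$ and $E=\cF_q$. In $\mathcal A$ the relative Ext sheaves satisfy
$$\cE xt^i_p(E\boxtimes\cO_V,\cG_j)\cong\Ext^i(E,K_j)\otimes W_j.$$
By the long exact sequences all the sheaves $\cE xt^i_p(E\boxtimes\cO_V,\cF)$ belong to $\mathcal W$. They are thus locally free on $V\setminus N$, where $\cF$ is flat, and so they commute with base change there. The identity of $E$ extends to a homomorphism $E\boxtimes\cO_V\to\cF$ over a neighbourhood of $q$, which is an isomorphism near $q$. The isomorphism class of $\cF_q$ is therefore locally constant on the connected set $V\setminus N$.
\end{proof}

\section{K\"ahler metrics and corollaries}\label{corollaries}

\begin{proof}[Proof of the Theorem]
We may suppose $S$ connected. Let $\cE$ be the twisted family and let $\omega_S$ be a hermitian form on $S$, obtained from local embeddings by a partition of unity.

By noetherian induction choose reduced closed subspaces $S_{red}=S_0\supset S_1\supset\dots\supset S_l=\emptyset$ with the following properties. The open subset $S_j\setminus S_{j+1}$ of $S_j$ is the set $A_j^\circ$ of an adapted desingularization $\pi_j:V_j\to A_j$ of an irreducible component $A_j$ of $S_j$. Moreover $V_j$ carries a non-zero vector bundle $W_j$ with the same twist as $\pi_j^*\cE$. For the latter property it suffices to blow up so that $\cE|_{\{x\}\times A_j}$ becomes locally free modulo torsion. Then $\pi_j^*\cE\otimes p^*W_j^\vee$ is an untwisted flat family of semistable sheaves. Put
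$$\lambda^j=\lambda(\pi_j^*\cE\otimes p^*W_j^\vee)/\rank W_j\in H^{1,1}_{BC}(V_j,\R)[t].$$
Its image in de Rham cohomology is $\pi_j^*\lambda(\cE)$. Strata of dimension zero carry no currents and will be ignored.

\emph{Step 1. For $T\in\cP(V_j)$ one has $\lambda^j\cdot T\succeq0$, and the inequality is strict if $\langle T,\pi_j^*\omega_S\rangle>0$.}
Suppose first that $T$ is extremal. By Lemma \ref{lift}(1) it comes from a generic current on a desingularization of a subvariety $A\subset V_j$, and Theorem \ref{positivity} gives the inequality. In case of equality, the same theorem and hypothesis (2) show that $\pi_j(A)$ is a point, so $\langle T,\pi_j^*\omega_S\rangle=0$.

On the compact convex set of currents of mass one, minimize successively the coefficients of $\lambda^j\cdot T$, starting with that of $t^{n-1}$. The result is a non-empty closed face, which contains an extreme point. This proves the inequality for all $T$. The set where equality holds is then a closed face. The function $\langle T,\pi_j^*\omega_S\rangle$ vanishes at its extreme points, hence on the whole face by the Krein-Milman theorem.

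\emph{Step 2. Choice of the class.}
Let $C$ be a constant as in Lemma \ref{mass} for all the $\pi_j$. Consider the compact set
$$\cK=\coprod_j\{T\in\cP(V_j)\mid\langle T,\omega_{V_j}\rangle=1,\ \langle T,\pi_j^*\omega_S\rangle\ge1/C\}.$$
The coefficients $h_k$ of $\lambda^j\cdot T$ are continuous functions on $\cK$, and $\sum h_kt^k\succ0$ at each point. Let $\cK_k$ be the compact subset where $h_i=0$ for all $i>k$. Then $h_0>0$ on $\cK_0$. For $k\ge1$ the function $h_k$ is non-negative on $\cK_k$, with zero set $\cK_{k-1}$. By induction $\sum_{i\le k}t_ih_i>0$ on $\cK_k$ if $t_0>0$ and each $t_i$ is large enough with respect to the preceding ones.

For such a choice put $\gamma=\sum t_k\lambda_k(\cE)$ and $\gamma^j=\sum t_k\lambda^j_k$. By Lemma \ref{mass} there is $\delta>0$ such that
\begin{equation}\label{strict}
\gamma^j\cdot T\ge\delta\langle T,\omega_{V_j}\rangle
\end{equation}
for all $T\in\cP(V_j)$ concentrated on $\pi_j^{-1}(A_j^\circ)$.

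Inequality \eqref{strict} holds in particular for all smooth $T$. By Lamari's lemma \cite[Lemme 3.3]{Lam99} this means that $\gamma^j$ contains a current $\ge\delta\omega_{V_j}$. By \cite[Theorem 3.4]{DP04} the manifold $V_j$ is then bimeromorphic to a K\"ahler manifold, so its Bott-Chern cohomology injects into its de Rham cohomology. By Proposition \ref{potentials} there is a form with potentials $\theta$ on $S$ in the class $\gamma$. It follows that $\pi_j^*\theta$ represents $\gamma^j$ in Bott-Chern cohomology.

\emph{Step 3. Duality.}
Let $U$ be the compact space of Zariski tangent vectors of $S$ of length one. Suppose that there is no smooth function $u$ on $S$ for which $\theta+dd^cu$ is positive on $U$. By the Hahn-Banach theorem there is then a non-zero positive measure $\sigma$ on $U$ such that
$$\int\theta(\xi)\,d\sigma\le0,\qquad\int dd^cu(\xi)\,d\sigma=0\quad\text{for all }u.$$
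Call a measure with the second property \emph{closed}. Let $\sigma_j$ be the part of $\sigma$ lying over $A_j^\circ$, and assume inductively that $\sigma_j+\sigma_{j+1}+\cdots$ is closed. This measure lies over $S_j$. The test functions $\rho\sum|f_i|^2$, with $f_i$ local generators of the ideal of $S_j$, show that it is carried by the tangent vectors of $S_j$.

Thus $\sigma_j$ defines a positive $dd^c$-closed current on the manifold $A_j^\circ$. By Lemmas \ref{mass} and \ref{extension} this current extends by zero to $T_j\in\cP(V_j)$. In particular $\sigma_j$ is closed, and the induction continues. Now \eqref{strict} gives
$$\int\theta(\xi)\,d\sigma=\sum_j\gamma^j\cdot T_j>0,$$
a contradiction. So some $\theta+dd^cu$ is a K\"ahler form on $S$.
\end{proof}

Applying the Theorem to the twisted universal family, we obtain the main application.

\begin{Cor}\label{moduli}
Every compact complex subspace of $M^s(X,\omega)$ is K\"ahler. In particular the moduli space of stable torsion free sheaves with given Chern character, with its possibly non-reduced structure, is K\"ahler whenever it is compact. On such a space the Petersson-Weil class $\lambda_{n-1}$ is a limit of K\"ahler classes.
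\end{Cor}

\begin{Cor}
Let $X$ be a K3 surface or a two-dimensional complex torus, with any K\"ahler class $\omega$. Then every compact connected component of $M^s(X,\omega)$ carries a hyperk\"ahler metric.
\end{Cor}

\begin{proof}
Such a component is smooth and has a non-degenerate holomorphic two-form by \cite{Muk84}. It is K\"ahler by Corollary \ref{moduli}. By \cite{Yau78} it has a Ricci-flat K\"ahler metric, for which the two-form is parallel.
\end{proof}

Finally, the Theorem restricts the manifolds which can parametrize stable sheaves, a question considered in \cite{Tel08}.

\begin{Cor}
Suppose that a connected compact complex manifold $V$ parametrizes a flat family of stable torsion free sheaves on $(X,\omega)$ whose Kodaira-Spencer map is injective at some point. Then $V$ is bimeromorphic to a compact K\"ahler manifold.
\end{Cor}

\begin{proof}
The image of $V$ in $M^s(X,\omega)$ is K\"ahler by Corollary \ref{moduli}, and $V$ is generically finite over it. By Stein factorization $V$ is bimeromorphic to a finite cover of this image. Such a cover is K\"ahler, and so are its projective desingularizations, \cite{Var89}.
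\end{proof}

\end{document}
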